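\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[T1]{fontenc}

\def\C{\mathbb{C}} \def\N{\mathbb{N}} \def\PP{\mathbb{P}}
\def\OO{\mathscr{O}} \def\X{\mathscr{X}} \def\A{\mathscr{A}}
\def\J{\mathscr{J}} \def\I{\mathscr{I}} \def\Q{\mathscr{Q}}
\def\m{\mathfrak{m}}
\let\leq\leqslant \let\geq\geqslant
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{THM}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Hyperbolicity of general hypersurfaces via Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brotbek proved that a general sufficiently ample hypersurface of a smooth complex projective variety is hyperbolic, as Kobayashi had predicted for projective space. We give a short proof of this theorem. A hypersurface is hyperbolic if the tautological determinant on its punctual Hilbert scheme is ample. This condition is open even in mixed characteristic, so one example of each large degree in characteristic \(p\) suffices. We obtain it by restricting a general hypersurface of a product to the graph of an inseparable morphism.
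\end{abstract}

\maketitle

\section{Introduction}

A complex projective variety is \emph{hyperbolic} if every holomorphic map from \(\C\) to it is constant. By Brody's theorem \cite{Bro78}, this amounts to the non-degeneracy of its Kobayashi pseudodistance. Kobayashi \cite{Kob70} conjectured that general hypersurfaces of high degree in \(\PP^n\) have this property.

Examples were found by Brody and Green \cite{BG77} in \(\PP^3\), and by Masuda and Noguchi \cite{MN96} in all dimensions. General hypersurfaces have been treated along two main routes. The first is Siu's, in which one produces jet differentials and differentiates them along slanted vector fields \cite{DMR10,Siu15}. Combined with a technique of Riedl and Yang \cite{RY22}, it now gives degree bounds polynomial in \(n\), by the work of B\'erczi and Kirwan \cite{BK24} and of Cadorel \cite{Cad24}. The second is Brotbek's \cite{Bro17}, based on Wronskians. It was made effective by Deng \cite{Den20} and shortened by Demailly \cite{Dem20}. In another direction, a recent preprint of Guo, Hou and Xie \cite{GHX26} reaches the degree \(2n-2\) for large \(n\), for a set of equations of full measure rather than a Zariski open set.

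We give a simpler proof of Brotbek's theorem, in its original generality.

\begin{THM}
Let \(A\) be an ample line bundle on a smooth complex projective variety \(X\). There is an integer \(d_0\) such that, for every \(d\geq d_0\), all the hypersurfaces in some non-empty Zariski open subset of \(|A^d|\) are hyperbolic.
\end{THM}

The simplest earlier proof we know is Demailly's, written for \(A\) very ample. Like Brotbek's, it needs the Demailly--Semple tower, the blow-up of its Wronskian ideal, the vanishing theorem for jet differentials, and a study of the base locus of a system of Wronskians. None of these is used here. Nor do we use the stratification, Nakamaye's theorem or Benoist's codimension estimate from \cite{Bro17}, or the Morse inequalities and vector fields of the first route. On the analytic side we need only Brody's lemma, Cauchy's inequalities and Liouville's theorem. On the algebraic side we need the general properties of ample line bundles and one dimension count. As in \cite{Bro17}, and unlike in \cite{Den20,Dem20}, we do not compute \(d_0\).

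Here is the idea when \(X=\PP^n\). Let \(P\) be the space of subschemes \(Z\subset X\) of length \(n+1\) supported at one point \(\pi(Z)\), and let \(\Lambda\) be the line bundle on \(P\) with fibres \(\det H^0(\OO_Z)\). We look for a hypersurface such that \(\Lambda\) is ample on the locus of those \(Z\) which it contains. Take a general bihomogeneous polynomial \(G(x,y)\) of large bidegree on \(X\times\PP^n\). The set
\[
W=\{(Z,y)\in P\times\PP^n\mid G(\cdot,y)|_Z=0\}
\]
is then finite over \(P\). Hence, for suitable \(M\) and \(c\), the bundle \(\Lambda^M\otimes\pi^*\OO_X(Mc)\otimes\OO_{\PP^n}(-1)\) is ample on \(W\). Now work in characteristic \(p>n\) and put
\[
F(x)=G\big(x,(x_0^{ps},\dots,x_n^{ps})\big).
\]
A \(p\)-th power is \emph{constant} on each \(Z\). So the locus \(\{Z\mid F|_Z=0\}\) embeds in \(W\), and \(\OO_{\PP^n}(-1)\) restricts on it to \(\pi^*\OO_X(-ps)\). For large \(s\) this cancels the twist by \(\OO_X(Mc)\), and \(\Lambda\) is ample on the locus. Openness of ampleness brings us back to characteristic zero.

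Several ingredients come from earlier work. The plan of checking an open ampleness condition on one example, the substitution of high powers in a bihomogeneous equation, and the use of an incidence variety as the source of positivity are taken from Brotbek \cite{Bro17} and Brotbek--Darondeau \cite{BD18}. Punctual subschemes, viewed in a Grassmannian, are used to compactify jets of curves in the work of B\'erczi \cite{Ber13,Ber17}. Our use of Liouville's theorem adapts the classical proof of the vanishing theorem for Brody curves (see \cite[\S8]{Dem20}). The dimension count is modelled on the construction of hypersurfaces without grids in extremal graph theory \cite{BBK13,Buk15}, and gaining positivity from Frobenius is familiar from Mori \cite{Mor79}. What we believe to be new is the criterion on the whole punctual Hilbert scheme and its verification in characteristic \(p\).

Section \ref{se:punctual} introduces the condition \eqref{eq:star} and shows that it is open and implies hyperbolicity. Section \ref{se:proof} constructs the examples and deduces the Main Theorem.

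\medskip
We use freely the following standard facts about line bundles on projective schemes over a field. Ampleness is preserved by finite pull-back, and can be tested after extending the field or passing to the reduced subscheme. If \(L\) is ample and \(L'\) is arbitrary, then \(L^M\otimes L'\) is ample for large \(M\); one can take \(M=1\) if a positive power of \(L'\) is globally generated. A relatively ample bundle becomes ample after twisting by a high power of an ample bundle from the base.

\section{A line bundle on the punctual Hilbert scheme}\label{se:punctual}

Throughout this section \(k\geq 1\) is a fixed integer.

\subsection{The punctual Hilbert scheme}\label{sse:Hilb}
Let \(X\to S\) be a smooth projective morphism, with \(S\) noetherian. Let \(\J\) be the sheaf of relative \(k\)-jets of functions, that is, of principal parts of order \(k\) \cite[\S16]{EGA4}. It is a vector bundle of algebras on \(X\), its formation commutes with base change, and taking the \(k\)-jet is a ring homomorphism \(j:\OO_X\to\J\). When \(S\) is the spectrum of an algebraically closed field, the fibre of \(\J\) at a closed point \(x\) is \(\OO_{X,x}/\m_x^{k+1}\), and the value of \(ju\) at \(x\) is the class of \(u\).

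Let \(\pi:\Gr\to X\) be the Grassmann bundle of rank \(k+1\) quotients of \(\J\), with its universal sequence
\[
0\to\I\to\pi^*\J\to\Q\to0.
\]
The Pl\"ucker bundle \(\Lambda:=\det\Q\) is \(\pi\)-ample. Define \(P\subset\Gr\) to be the closed subscheme on which \(\I\) is an ideal, namely the zero scheme of the multiplication map \(\I\otimes\pi^*\J\to\Q\). On \(P\), the bundle \(\Q\) is a bundle of algebras. We keep the letters \(\pi\) and \(\Lambda\) for all restrictions.

Let \(F\) be a global section of a line bundle on \(X\). In a local trivialization \(F\) is a function, and \(jF\) induces a local section of \(\Q|_P\). A change of trivialization multiplies this section by a unit of \(\Q|_P\). The zero schemes of these local sections therefore glue to a closed subscheme
\[
P_F\subset P.
\]
By construction, \(P\) and \(P_F\) are proper over \(S\), and \(P\), \(P_F\) and \(\Lambda\) commute with every base change.

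Over an algebraically closed field, the maximal ideal of a local algebra of length \(k+1\) has zero \((k+1)\)-th power. So the closed points of \(P\) are exactly the subschemes \(Z\subset X\) of length \(k+1\) supported at a single point, which is \(\pi(Z)\). Such a \(Z\) lies in \(P_F\) if and only if \(F|_Z=0\).

\subsection{Lifting entire curves}
In this subsection \(S=\Spec\C\) and \(H=\{F=0\}\). Fix hermitian metrics on \(T_X\) and \(\J\). Give \(\Q\) the quotient metric and \(\Lambda\) its determinant. We first recall Brody's lemma \cite{Bro78}, with its usual proof.

\begin{lemma}\label{lem:Brody}
If \(H\) is not hyperbolic, there is a non-constant holomorphic map \(f:\C\to H\) with \(\|f'\|\) bounded.
\end{lemma}

\begin{proof}
Let \(\gamma:\C\to H\) be non-constant and holomorphic. Let \(\mu_\rho\) be the maximum of \((\rho-|t|)\|\gamma'(t)\|\) on the disc \(|t|\leq\rho\), attained at \(t_\rho\). Then \(\mu_\rho\to\infty\) as \(\rho\to\infty\). The map \(f_\rho(t)=\gamma\big(t_\rho+t/\|\gamma'(t_\rho)\|\big)\) satisfies \(\|f_\rho'(0)\|=1\), and \(\|f'_\rho(t)\|\leq2\) for \(|t|\leq\mu_\rho/2\). Since \(H\) is compact, Ascoli's theorem provides a locally uniform limit \(f\) as required.
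\end{proof}

\begin{lemma}\label{lem:lift}
Let \(f\) be as in Lemma \ref{lem:Brody} and let \(\Omega=\{t\in\C\mid f'(t)\neq0\}\). There exist a holomorphic map \(g:\Omega\to P_F\) with \(\pi\circ g=f|_\Omega\) and a holomorphic isomorphism \(\sigma:g^*\Lambda\to\OO_\Omega\) whose norm is bounded above.
\end{lemma}

\begin{proof}
For \(t\in\C\), consider the homomorphism of algebras
\[
\theta_t:\OO_{X,f(t)}/\m_{f(t)}^{k+1}\longrightarrow\C[\varepsilon]/(\varepsilon^{k+1})=\C^{k+1},\qquad u\longmapsto u\big(f(t+\varepsilon)\big).
\]
On a chart with holomorphic coordinates \(z\), the classes of the \((z-z(x))^\alpha\), \(|\alpha|\leq k\), form a holomorphic frame of \(\J\) as \(x\) varies. In this frame the entries of \(\theta_t\) are universal polynomials in the first \(k\) derivatives of \(z\circ f\) at \(t\). Thus \(\theta:f^*\J\to\OO_\C^{k+1}\) is holomorphic.

It is also bounded. Indeed, cover \(X\) by finitely many compact sets \(X_i\), each contained in a chart \(U_i\) with bounded coordinates. As \(f\) is Lipschitz, there is \(r>0\) such that \(f\) maps the disc of centre \(t\) and radius \(r\) into \(U_i\) whenever \(f(t)\in X_i\). Cauchy's inequalities then bound the entries of \(\theta_t\) uniformly on \(f^{-1}(X_i)\). Over the compact set \(X_i\), the norm defined by the frame is equivalent to the metric of \(\J\). Hence \(\sup_t\|\theta_t\|<\infty\).

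Let \(t\in\Omega\). The image of \(\theta_t\) is a subalgebra containing an element of order exactly one in \(\varepsilon\), so \(\theta_t\) is onto. Its kernel is an ideal, and it contains the local expression of \(F\) because \(f(\C)\subset H\). Therefore \(\theta\) defines a holomorphic map \(g:\Omega\to\Gr\) lifting \(f\), with image in \(P_F\), together with an isomorphism \(g^*\Q\to\OO_\Omega^{k+1}\) of norm \(\|\theta_t\|\) at \(t\). As \(\Omega\) is reduced, \(g\) factors through \(P_F\). Take for \(\sigma\) the determinant of this isomorphism; then \(\|\sigma_t\|\leq\|\theta_t\|^{k+1}\).
\end{proof}

\begin{remark}
Up to a constant, \(\sigma\) sends \(ju_0\wedge\dots\wedge ju_k\) to the Wronskian of \(u_0\circ f,\dots,u_k\circ f\). Thus \(P_F\) plays the part of the Wronskian blow-up of \cite{Bro17}. Being a zero scheme, it is compatible with specialization for free, even to singular hypersurfaces and to positive characteristic.
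\end{remark}

\subsection{An open condition implying hyperbolicity}
For \(X\) and \(F\) defined over a field, consider the condition
\begin{equation}\label{eq:star}\tag{$\ast$}
\Lambda\ \text{is ample on}\ P_F.
\end{equation}
It is insensitive to extension of the field.

\begin{proposition}\label{prop:star}
Let \(X\to S\) and \(F\) be as in Section \ref{sse:Hilb}.
\begin{enumerate}
\item The set of points \(b\in S\) such that the fibre \((X_b,F_b)\) satisfies \eqref{eq:star} is open.
\item If \(S=\Spec\C\) and \eqref{eq:star} holds, then \(H=\{F=0\}\) is hyperbolic.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If a line bundle is ample on one fibre of a proper morphism of noetherian schemes, it is ample on all fibres over an open neighbourhood of that point; no flatness is required \cite[Th\'eor\`eme 4.7.1]{EGA3}. Apply this to \(P_F\to S\), whose fibre at \(b\) is \(P_{F_b}\).

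(2) Suppose that \(H\) is not hyperbolic, and take \(f,\Omega,g,\sigma\) as in Lemmas \ref{lem:Brody} and \ref{lem:lift}. Choose \(m\geq1\) and sections \(\eta_0,\dots,\eta_l\in H^0(P_F,\Lambda^m)\) which embed \(P_F\) in \(\PP^l\). Their norms are bounded, since \(P_F\) is compact. So the holomorphic functions \(\sigma^{\otimes m}(g^*\eta_i)\) are bounded on \(\Omega\). As \(\C\setminus\Omega\) is discrete, they extend to \(\C\), and they are constant by Liouville's theorem. But these functions are homogeneous coordinates of \(g\) in \(\PP^l\). Hence \(g\) is constant, and so is \(f\), a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{se:proof}

\subsection{Setting}
From now on \(X\) has dimension \(n\geq1\) and we take \(k=n\), so that the points of \(P\) are subschemes of length \(n+1\). We shall prove the following statement.

\begin{theorem}\label{thm:charp}
Let \(K\) be an algebraically closed field of characteristic \(p>0\). Let \(X\) be a smooth projective \(K\)-scheme of pure dimension \(n\), and \(A\) an ample line bundle on \(X\). For every sufficiently large \(d\), some \(F\in H^0(X,A^d)\) satisfies \eqref{eq:star}.
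\end{theorem}

\begin{proof}[Theorem \ref{thm:charp} implies the Main Theorem]
By spreading out \cite[\S8 and \S17.7]{EGA4}, the complex pair \((X,A)\) comes from a pair \((\X,\A)\) over a finitely generated subring \(R\subset\C\), with \(\X\) smooth and projective of relative dimension \(n\) over \(R\) and \(\A\) ample. Choose a maximal ideal \(\mathfrak p\subset R\), and let \(K\) be an algebraic closure of the finite field \(R/\mathfrak p\). Take \(d_0\) such that for all \(d\geq d_0\) the conclusion of Theorem \ref{thm:charp} holds for \((\X_K,\A_K)\) and, by Serre vanishing, \(H^1(\X,\mathfrak p\OO_\X\otimes\A^d)=0\).

Fix \(d\geq d_0\) and generators \(F_1,\dots,F_N\) of the \(R\)-module \(H^0(\X,\A^d)\). They span \(H^0(X,A^d)\) over \(\C\), because \(\C\) is flat over \(R\). They span \(H^0(\X_K,\A_K^d)\) over \(K\), by the vanishing of the above \(H^1\).

Apply Proposition \ref{prop:star}(1) to \(S=\Spec R[\lambda_1,\dots,\lambda_N]\) and the section \(\sum\lambda_iF_i\) on \(\X\times_RS\). The locus \(U\subset S\) where \eqref{eq:star} holds is open. It is non-empty, since Theorem \ref{thm:charp} provides a \(K\)-point of it. Hence \(U\) contains the set \(\{h\neq0\}\) for some non-zero \(h\in R[\lambda_1,\dots,\lambda_N]\). As \(R\subset\C\), the polynomial \(h\) is also non-zero over \(\C\).

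For each \(\lambda\in\C^N\) with \(h(\lambda)\neq0\), the section \(\sum\lambda_iF_i\in H^0(X,A^d)\) thus satisfies \eqref{eq:star}, and its zero locus is hyperbolic by Proposition \ref{prop:star}(2). A linear surjection is Zariski open, so these sections form a non-empty Zariski open subset of \(H^0(X,A^d)\). The corresponding hypersurfaces form a non-empty Zariski open subset of \(|A^d|\).
\end{proof}

In the rest of the paper, \(K\), \(X\) and \(A\) are as in Theorem \ref{thm:charp}, and points are closed points.

\subsection{A finite incidence correspondence}
Set \(\delta=\dim P\geq1\). Fix \(e_0\geq1\) such that the restriction map
\begin{equation}\label{eq:onto}
H^0(X,A^e)\longrightarrow H^0(Z,A^e|_Z)\cong K^{n+1}
\end{equation}
is onto for all \(e\geq e_0\) and all \(Z\in P\). This is possible: if \(A^a\) is very ample, then \(A^{an}\) separates \(n\)-jets at every point, and so does \(A^e\) as soon as \(A^{e-an}\) is globally generated.

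For \(e\geq e_0\), let \(V_e=H^0(X,A^e)\otimes H^0(\PP^n,\OO(\delta))\). We write its elements in multi-index notation as
\[
G(x,y)=\sum_{|I|=\delta}a_I(x)\,y^I,\qquad a_I\in H^0(X,A^e).
\]
Applied to the family \(X\times\PP^n\to\PP^n\) and the section \(G\), the construction of Section \ref{sse:Hilb} gives a closed subscheme \(W_G\subset P\times\PP^n\). Its points are the pairs \((Z,y)\) such that \(G(\cdot,y)|_Z=0\).

\begin{lemma}\label{lem:finite}
For every \(e\geq e_0\) there is \(G\in V_e\) such that the projection \(\pr_1:W_G\to P\) is finite.
\end{lemma}

\begin{proof}
Let \(B\subset P\times(\PP^n)^{\delta+1}\) be the open set of tuples \((Z,y_0,\dots,y_\delta)\) with the \(y_i\) pairwise distinct. Then
\[
\dim B=\delta+n(\delta+1)=(n+1)(\delta+1)-1.
\]
Fix such a tuple, and coordinate vectors for the \(y_i\). Forms of degree \(\delta\) take arbitrary values at \(\delta+1\) distinct points, as one sees with products of linear forms. Tensoring this surjection with \eqref{eq:onto} shows that the linear map
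\[
V_e\longrightarrow H^0(Z,A^e|_Z)^{\oplus(\delta+1)},\qquad G\longmapsto\big(G(\cdot,y_i)|_Z\big)_{0\leq i\leq\delta}
\]
is onto. Its kernel therefore has codimension \((n+1)(\delta+1)=\dim B+1\).

It follows that the closed subset of \(B\times V_e\) defined by \(G(\cdot,y_i)|_Z=0\) for all \(i\) has dimension less than \(\dim V_e\). Take \(G\) outside its projection to \(V_e\). Then every fibre of \(W_G\to P\) has at most \(\delta\) points. This morphism is proper, so it is finite.
\end{proof}

\subsection{Proof of Theorem \ref{thm:charp}}
Fix a power \(q\) of \(p\) with \(q\geq n+1\). Since \(\Lambda\) is \(\pi\)-ample, we may also fix \(c\in\N\) such that \(\Lambda\otimes\pi^*A^c\) is ample on \(P\).

Let \(e\geq e_0\), and take \(G=\sum a_Iy^I\) as in Lemma \ref{lem:finite}. By finiteness, \(\pr_1^*(\Lambda\otimes\pi^*A^c)\) is ample on \(W_G\). So there is \(M\geq1\) such that
\begin{equation}\label{eq:ample}
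\pr_1^*(\Lambda\otimes\pi^*A^c)^M\otimes\pr_2^*\OO_{\PP^n}(-1)\quad\text{is ample on }W_G.
\end{equation}
Choose \(s_e\) such that, for all \(s\geq s_e\), the bundle \(A^s\) is globally generated and \(qs\geq Mc\). Let \(s\geq s_e\). As \(\dim X=n\), there are sections \(\tau_0,\dots,\tau_n\in H^0(X,A^s)\) without common zero. Put
\[
\varphi=[\tau_0^q:\dots:\tau_n^q]:X\to\PP^n
\qquad\text{and}\qquad
F=\sum_{|I|=\delta}a_I\tau^{qI}\in H^0(X,A^{e+q\delta s}).
\]
Note that \(\varphi^*\OO_{\PP^n}(1)=A^{qs}\). We claim that \(F\) satisfies \eqref{eq:star}.

Let \(Z\in P\) and \(x=\pi(Z)\). Trivialize \(A\) near \(x\), so that the \(a_I\) and the \(\tau_i\) become functions. Since \(q\) is a power of the characteristic and \(q\geq n+1\), we have
\[
\tau_i^q-\tau_i(x)^q=\big(\tau_i-\tau_i(x)\big)^q=0\quad\text{in }\OO_Z.
\]
Consequently
\[
F|_Z=\sum_{|I|=\delta}\tau(x)^{qI}\,a_I|_Z=G\big(\cdot,\varphi(x)\big)\big|_Z.
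\]
The graph embedding \(P\to P\times\PP^n\), \(Z\mapsto\big(Z,\varphi(\pi(Z))\big)\), therefore restricts to a closed immersion \((P_F)_{\rm red}\hookrightarrow W_G\). Pulling back \eqref{eq:ample}, we find that
\[
\Lambda^M\otimes\pi^*A^{Mc-qs}\quad\text{is ample on }(P_F)_{\rm red}.
\]
As \(qs\geq Mc\), a positive power of \(\pi^*A^{qs-Mc}\) is globally generated. Tensoring with \(\pi^*A^{qs-Mc}\) shows that \(\Lambda^M\) is ample on \((P_F)_{\rm red}\). Hence \(\Lambda\) is ample on \(P_F\), as claimed.

We have thus found a section satisfying \eqref{eq:star} in every degree \(d=e+q\delta s\) with \(e\geq e_0\) and \(s\geq s_e\). The integers \(q\) and \(\delta\) do not depend on \(e\). Letting \(e\) run through the \(q\delta\) values \(e_0,\dots,e_0+q\delta-1\), we obtain every \(d\) which is at least the maximum of the corresponding numbers \(e+q\delta s_e\). This proves Theorem \ref{thm:charp}, and with it the Main Theorem.\qed

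\end{document}
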